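\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\tm}{\mathsf{time}}
\newcommand{\gen}{\mathsf{gen}}
\newcommand{\dist}{\mathrm{dist}}

\title{On Directed Steiner Tree in planar and minor-free digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic $(1+\varepsilon)$-approximation algorithm with running time $n^{\Oh(\varepsilon^{-7}\log^{13}n)}$ for \textsc{Directed Steiner Tree} and \textsc{Strongly Connected Steiner Subgraph} in planar digraphs. Hence neither problem is APX-hard there, unless NP has quasi-polynomial-time algorithms. The best published ratio for both was $\Oh(\log k)$, where $k$ is the number of terminals. The algorithm works in all digraphs excluding a fixed minor, and it also yields an approximation scheme for \textsc{Node-Weighted Steiner Tree}.
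\end{abstract}

\section{Introduction}

An instance of \textsc{Directed Steiner Tree} (\textsc{DST}) consists of a digraph with nonnegative arc costs, a root $s$, and $k$ terminals. The task is to find a cheapest set of arcs that contains a path from $s$ to every terminal. In \textsc{Strongly Connected Steiner Subgraph} (\textsc{SCSS}) there is no root, and every terminal has to reach every other one.

In general digraphs, \textsc{DST} can be approximated within $\Oh(k^{\delta})$ in polynomial time for every fixed $\delta>0$~\cite{Charikar}, and within $\Oh(\log^2k/\log\log k)$ in quasi-polynomial time~\cite{GLL}. A ratio of $\log^{2-\delta}k$ would give randomized quasi-polynomial-time algorithms for NP~\cite{HK}. Any ratio for \textsc{DST} transfers to \textsc{SCSS} with the loss of a factor $2$.

In undirected graphs, planarity makes Steiner trees much easier to approximate. Borradaile, Klein and Mathieu~\cite{BKM} gave a polynomial-time approximation scheme for planar graphs with edge costs. For minor-free graphs, a quasi-polynomial-time scheme follows from the embeddings of Cohen-Addad et al.~\cite{CLPP}. These methods depend on the costs forming a metric, and they do not even cover costs on vertices. That variant, \textsc{Node-Weighted Steiner Tree}, is a special case of \textsc{DST}. It has a constant-factor approximation in minor-free graphs~\cite{DHK}, with ratio $2.4$ in planar graphs~\cite{BY}.

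For \textsc{DST} in planar digraphs, Friggstad and Mousavi~\cite{FMplanar} obtained ratio $\Oh(\log k)$, and Chekuri et al.~\cite{Chekuri} extended their approach to related problems. A constant ratio is known for minor-free instances in which no arc joins two non-terminals~\cite{FMquasi}. On the hardness side there is only NP-hardness. To our knowledge, it has been open whether planar \textsc{DST} is APX-hard, and also whether it admits a constant ratio, even in quasi-polynomial time.

\subparagraph*{Our contribution.} We determine the approximability of both problems in quasi-polynomial time.

\begin{theorem}\label{thm:main}
Let $\Cc$ be a minor-closed class that excludes some graph. There is a deterministic algorithm that, given $\varepsilon\in(0,1]$ and an instance of \textsc{DST} or \textsc{SCSS} on $n$ vertices whose underlying undirected graph is in $\Cc$, finds a solution of cost at most $1+\varepsilon$ times the optimum in time $n^{\Oh(\varepsilon^{-7}\log^{13}n)}$.
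\end{theorem}

Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$, it follows that neither problem is APX-hard on $\Cc$. We do not obtain a polynomial-time scheme, and its existence remains open.

To express \textsc{Node-Weighted Steiner Tree} as \textsc{DST}, replace each edge by two opposite arcs, give each arc the cost of its head, and use any terminal as the root. Making all vertices terminals in \textsc{SCSS} gives the problem of finding a cheapest strongly connected spanning subgraph, for which the classic ratio is $2$~\cite{FJ}. This gives the following.

\begin{corollary}
The conclusion of Theorem~\ref{thm:main} also holds for \textsc{Node-Weighted Steiner Tree} and for minimum-cost strongly connected spanning subgraphs.
\end{corollary}

Our approach resembles an idea of Bonamy et al.~\cite{Bonamy}, developed for \textsc{Directed Feedback Vertex Set}. They describe a partial solution by its \emph{connectivity pattern}, the reachability relation that it induces on a separator. When two paths meet, the start of each reaches the end of the other. They deduce that in a disk the pattern is \emph{generated} by a sparse relation, and so there are few patterns to enumerate.

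Their generating relations have size linear in the separator, whereas our separators may have $\Omega(n)$ vertices. We therefore cannot apply their counting theorem, and we prove a counterpart of it (Theorem~\ref{thm:patterns}). We use a separator made of few directed paths and add these paths to the solution. Every path of the solution that changes sides then meets one of them. We show that the relevant part of the pattern is generated by a relation of \emph{polylogarithmic} size. The algorithm guesses this relation and solves the two sides independently.

That a directed path needs only its first reachable vertex to be recorded goes back to Thorup~\cite{Thorup}, and is also used by Jain and Tewari~\cite{JT}. Friggstad and Mousavi~\cite{FMplanar} buy separators made of paths from the root. These may cost as much as the optimum at every level of recursion, which accounts for their factor $\log k$. Our paths are much cheaper, but they do not start at the root. This creates the main difficulty: each side may rely on the other to reach the separator, and the dependence may be circular.

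We break long and short cycles of dependence in different ways. Long cycles are cut by a low-diameter decomposition. An optimal solution uses few of the cut arcs, and we guess the order in which it reaches them. Short cycles lie in strongly connected components of small diameter. We choose the separator so that, with few exceptions, the components that it meets carry very little of the optimal cost. We can then afford to pay again for the last stretch of every path on which the separator depends.

The remaining tools are adapted from earlier work. Recursing on a guessed separator that damages a small part of the optimum is the framework of Adamaszek and Wiese~\cite{AW}, used in planar graphs by Pilipczuk, van Leeuwen and Wiese~\cite{PLW}. Our separators combine the Voronoi separators of Marx and Pilipczuk~\cite{MP}, the layerings of Baker~\cite{Baker} and Thorup~\cite{Thorup}, and the treatment of apices and vortices in~\cite{AG,Grohe}.

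\subparagraph*{Organization.} Section~\ref{sec:prelim} defines the more general problem on which we recurse. Section~\ref{sec:patterns} constructs the generating relations, and Section~\ref{sec:split} uses them to split an instance whose strongly connected components have small diameter. Section~\ref{sec:tame} reduces to such instances. Theorem~\ref{thm:main} is proved in Section~\ref{sec:algo}, and Section~\ref{sec:concl} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subparagraph*{Notation.} The class $\Cc$ is fixed, and constants may depend on it. Our digraphs have $n\geq2$ vertices, no loops or parallel arcs, and underlying graphs in $\Cc$. Opposite arcs are allowed. Paths in digraphs are directed and may consist of one vertex. For a set $B$ of arcs, $c(B)$ is its total cost, and $c_B$ is the cost function obtained from $c$ by making the arcs of $B$ free. We write $\log$ for the binary logarithm. Running times omit factors polynomial in the bit length of the input numbers.

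A \emph{component} of a digraph is a component of its underlying graph, and a \emph{cluster} is a strongly connected component. A path between two vertices of a cluster stays in that cluster. For $\Delta>0$, a digraph is \emph{$\Delta$-tame} if every arc costs at most $\Delta$, and $\dist(u,v)\leq\Delta$ whenever $u$ and $v$ are in the same cluster. In a rooted undirected forest, the \emph{root path} of a vertex consists of the vertex and all its ancestors.

\subparagraph*{Canonical paths.} Number the arcs $e_1,e_2,\ldots$, compare paths by cost, and break ties by the sum of $2^i$ over their arcs $e_i$. The best path from $u$ to $v$ is called \emph{canonical}. There are at most $n^2$ canonical paths, and their subpaths are canonical. The best paths from a set $U$ to the vertices reachable from it are canonical, meet $U$ only in their first vertices, and form a forest. The symmetric statement holds for best paths to $U$.

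\subparagraph*{Schedules.} A \emph{schedule} $\sigma=(r,d)$ gives every vertex $v$ a \emph{release time} $r(v)$ and a \emph{deadline} $d(v)$. These come from a linearly ordered set with largest element $\infty$, and only their order matters. For a set $H$ of arcs, let
\[
\tm_H(v)=\min\{r(u)\colon H\text{ contains a path from $u$ to $v$}\},
\]
where $u=v$ is allowed. We say that $H$ \emph{meets} $\sigma$ if $\tm_H(v)\leq d(v)$ for all $v$. The function $\tm_H$ does not increase along paths of $H$. In particular, if a path of $H$ leads to $v$ from a vertex released at $\tm_H(v)$, then $\tm_H$ is constant on this path.

An \emph{instance} is a tuple $I=(G,c,\sigma,\bar\sigma)$ with two schedules. A \emph{solution} is a set of arcs that meets $\sigma$ and whose reversal meets $\bar\sigma$. The minimum cost of a solution is $\opt(I)$. A \emph{terminal} is a vertex with a finite deadline in either schedule. The instance has \emph{rank} at most $a$ if each schedule has at most $a$ distinct finite release times.

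A solution is \emph{$\Delta$-shallow} if it can be written as $H\cup\bar H$, where $H$ meets $\sigma$, the reversal of $\bar H$ meets $\bar\sigma$, and neither $H$ nor $\bar H$ contains a path of cost greater than $\Delta$.

Both of our problems are instances of rank $1$. For \textsc{DST}, let $\sigma$ release the root at time $0$ and give all terminals deadline $0$, and set all other values of $\sigma$ and $\bar\sigma$ to $\infty$. For \textsc{SCSS}, take any terminal as the root, define $\sigma$ in the same way, and put $\bar\sigma=\sigma$.

\subparagraph*{Few terminals.} The recursion ends with an exact algorithm of Feldman and Ruhl.

\begin{theorem}[\cite{FR}]\label{thm:FR}
Given a digraph with nonnegative arc costs and $k$ ordered pairs of vertices, a cheapest arc set containing a path for every pair can be found in time $n^{\Oh(k)}$.
\end{theorem}

Thus an instance with $k\geq1$ terminals can be solved in time $n^{\Oh(k)}$: for each finite deadline, guess the other end of a path that serves it.

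\subparagraph*{Excluded minors.} A graph is \emph{$g$-nearly embeddable} if it is a union $\Gamma_0\cup\Gamma_1\cup\dots\cup\Gamma_g$ of the following form. The graph $\Gamma_0$ is embedded in a surface of Euler genus at most $g$ and avoids the interiors of $g$ disjoint closed disks. The \emph{vortices} $\Gamma_1,\ldots,\Gamma_g$ are pairwise disjoint and possibly empty. The vertices $x_1,\ldots,x_j$ that $\Gamma_i$ shares with $\Gamma_0$ lie in this order on the boundary of the $i$-th disk, and are called \emph{attachments}. Finally, $\Gamma_i$ has a path decomposition with bags $D_{x_1},\ldots,D_{x_j}$ of size at most $g$, where $x\in D_x$ for each attachment $x$.

In a tree decomposition, the \emph{torso} of a bag is the graph induced by the bag, with each intersection with a neighboring bag turned into a clique.

\begin{theorem}[\cite{RS}]\label{thm:RS}
There is a constant $g$ such that every graph in $\Cc$ has a tree decomposition in which neighboring bags share at most $g$ vertices, and every torso becomes $g$-nearly embeddable after deleting at most $g$ vertices.
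\end{theorem}

We also use that a graph of bounded genus on $m$ vertices has treewidth $\Oh(\sqrt m)$; see~\cite{AST}.

\section{Connectivity patterns}\label{sec:patterns}

Fix a digraph $G$ with costs $c$ and a schedule $\sigma=(r,d)$. Throughout this section, $\tm$ refers to $\sigma$. Let $\Ss$ be a family of paths, with vertex set $V(\Ss)$ and arc set $B$. These paths will form the separator. For a set $H$ of arcs, the part of its connectivity pattern that we need is the restriction of $\tm_{H\cup B}$ to $V(\Ss)$. We generate it from a few triples of the following kind.

\begin{definition}
A \emph{link} is a triple $(y,x,\tau)$, where $\tau$ is a finite release time of $\sigma$, the digraph $G$ has a path from $y$ to $x$, and
\[
r(y)\leq\tau\qquad\text{or}\qquad\text{$y$ and $x$ lie in different clusters}.
\]
Its \emph{cost} is the distance from $y$ to $x$ under $c_B$. The pattern \emph{generated} by a set $R$ of links is
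\[
\gen_R(v)=\min\{\tau\colon (y,x,\tau)\in R\text{ and $B$ contains a path from $x$ to $v$}\},
\]
where $\min\emptyset=\infty$. The schedule $\sigma^R=(r^R,d^R)$ is obtained from $\sigma$ by replacing, for each $(y,x,\tau)\in R$, the release time of $x$ and the deadline of $y$ by their minima with $\tau$.
\end{definition}

So a link promises that $x$ is reached by time $\tau$, and in return demands that $y$ is. The displayed condition prevents circular promises.

\begin{lemma}\label{lem:sound}
Let $R$ be a set of links. If $H$ meets $\sigma^R$ and contains a path from $y$ to $x$ for every $(y,x,\tau)\in R$, then $H$ meets $\sigma$.
\end{lemma}
\begin{proof}
We prove that $\tm_H(x)\leq r^R(x)$ for all $x$, by induction along a topological order of the clusters. This is clear if $r^R(x)=r(x)$. Otherwise there is a link $(y,x,\tau)\in R$ with $\tau=r^R(x)$, and it suffices to show $\tm_H(y)\leq\tau$. This is clear if $r(y)\leq\tau$, so suppose that the cluster of $y$ strictly precedes that of $x$. Since $d^R(y)\leq\tau$, some vertex $u$ with $r^R(u)\leq\tau$ reaches $y$ in $H$. The cluster of $u$ also strictly precedes that of $x$. By induction, $\tm_H(y)\leq\tm_H(u)\leq\tau$.

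Now every vertex $v$ is reached in $H$ from some $u$ with $r^R(u)\leq d^R(v)\leq d(v)$. Hence $\tm_H(v)\leq\tm_H(u)\leq d(v)$.
\end{proof}

Links have to be paid for, and this restricts the paths that we may put in $\Ss$. Given a set $E$ of arcs, the \emph{weight} of a cluster is the total cost of the arcs of $E$ with an endpoint in it. A path is \emph{$\kappa$-light for $E$} if it costs at most $\Delta$, and the clusters that it meets, apart from at most $\kappa$ \emph{exempt} ones, have total weight at most $\Delta$. This notion is unaffected by reversing all arcs.

\begin{theorem}\label{thm:patterns}
Suppose that $G$ is $\Delta$-tame, $\sigma$ has at most $a$ distinct finite release times, and $\Ss$ consists of at most $p$ paths, each $\kappa$-light for $E$. Then for every $H\subseteq E$ there is a set $R$ of at most $p(a+\kappa)$ links, of total cost at most $(2\kappa+1)p\Delta$, such that
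\begin{enumerate}[label=(\alph*),nosep]
\item $\gen_R(v)\leq\tm_{H\cup B}(v)$ for every $v\in V(\Ss)$, and
\item $\tm_{H\cup B}(y)\leq\tau$ for every $(y,x,\tau)\in R$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $\tm$ for $\tm_{H\cup B}$. For every vertex $z$ with $\tm(z)<\infty$, choose a path $Q_z$ in $H\cup B$ that leads to $z$ from a vertex released at $\tm(z)$. All vertices of $Q_z$ have the same time. Let $y_z$ be the last vertex of $Q_z$ outside the cluster of $z$. If there is none, let $y_z$ be the first vertex of $Q_z$. For every $x$ in the cluster of $z$, the triple $(y_z,x,\tm(z))$ is a link that satisfies (b). Its cost is at most $2\Delta$, because $G$ is $\Delta$-tame and at most one arc is needed to get from $y_z$ into the cluster.

For each $P\in\Ss$ we put links of two kinds in $R$.
\begin{itemize}[nosep]
\item For each exempt cluster of $P$, let $x$ and $z$ be the first and last vertices of $P$ in it. If $\tm(z)<\infty$, add $(y_z,x,\tm(z))$.
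\item For each finite value $\tau$ of $\tm$ on $P$, let $z$ be the first vertex of $P$ with this value. If the cluster of $z$ is not exempt, add $(y_z,z,\tau)$.
\end{itemize}
This gives at most $\kappa+a$ links for $P$.

To check (a), let $v\in V(P)$ have finite time $\tau$, and let $z$ be the first vertex of $P$ with time $\tau$. If the cluster of $z$ is not exempt, then the link $(y_z,z,\tau)$ shows that $\gen_R(v)\leq\tau$. Otherwise, the link added for that cluster enters $P$ at or before $z$. Its time is at most $\tau$, since $\tm$ does not increase along $P$.

The links of the first kind for $P$ cost at most $2\kappa\Delta$ in total. A link $(y_z,z,\tau)$ of the second kind costs no more than the arcs of $H$ on the part of $Q_z$ from $y_z$ to $z$. These arcs have their heads in the cluster of $z$, so they count towards its weight. The paths $Q_z$ used for different values $\tau$ are vertex-disjoint, as $\tm$ is constant on each. Hence the links of the second kind together cost at most the weight of the non-exempt clusters met by $P$, which is at most $\Delta$.
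\end{proof}

\section{Splitting tame digraphs}\label{sec:split}

In this section we find a balanced separator made of light paths, and use Theorem~\ref{thm:patterns} to split an instance along it.

\subparagraph*{Separators made of root paths.} The next two lemmas concern undirected graphs. What matters in them is that the number of paths is sublinear in the number of trees.

\begin{lemma}\label{lem:surface}
Let $T$ be a triangulation of a surface of bounded Euler genus, and let $F$ be a rooted spanning forest of $T$ with $m$ trees. Then $T$ has a tree decomposition in which every bag is a union of $\Oh(\sqrt m)$ root paths of $F$.
\end{lemma}
\begin{proof}
Let $g$ be the Euler genus, and let $D$ be the dual of $T$ without the edges dual to $F$. Since $F$ is a forest, $D$ is connected. By Euler's formula, $D$ has $m+g-1$ edges more than a spanning tree. Repeatedly deleting vertices of degree $1$ and suppressing vertices of degree $2$ leaves $\Oh(m)$ vertices. Hence $D$ has a tree decomposition of width $\Oh(\sqrt m)$. In each bag, replace each face by the root paths of its three corners.

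Every edge of $T$ now lies in a bag. A vertex $v$ lies in a bag exactly when the original bag contained a face incident with the subtree $F_v$ of descendants of $v$. The boundary of a thin neighborhood of $F_v$ is a closed curve that visits exactly these faces. The only edge of $F$ that it can cross joins $v$ to its parent, and is crossed once. So these faces induce a connected subgraph of $D$, and the bags containing $v$ form a subtree.
\end{proof}

\begin{lemma}\label{lem:sep}
There is an integer $\kappa\geq1$ with the following property. For every $G\in\Cc$ and $K\subseteq V(G)$ there is a set $A$ of at most $\kappa$ vertices such that, for every rooted forest $F\subseteq G-A$ with $m\geq1$ trees, one can delete at most $\kappa\sqrt m$ root paths of $F$ from $G[V(F)]$ so that each remaining component has at most $|K|/2$ vertices of $K$.
\end{lemma}
\begin{proof}
Take the decomposition of Theorem~\ref{thm:RS}, and choose a bag $Y$ such that each component of $G-Y$ has at most $|K|/2$ vertices of $K$. The neighborhood of each such component is a clique of size at most $g$ in the torso of $Y$. Let $A$ be the set deleted from this torso, and let $\Gamma=\Gamma_0\cup\dots\cup\Gamma_g$ be the rest of the torso.

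Given $F$, put $Y'=Y\cap V(F)$. Make each vertex of $Y'$ a child of its nearest proper ancestor in $Y'$, if it has one. This gives a rooted forest $F'\subseteq\Gamma$. A root of $F'$ is either a root of $F$ or a neighbor of a component of $G-Y$ containing a root of $F$. Thus $F'$ has $\Oh(m)$ trees.

We next decompose $\Gamma[Y']$. In the disk of each vortex, join consecutive attachments that are not yet adjacent in $\Gamma_0$, and add a \emph{hub} adjacent to all its attachments. By adding further vertices and edges, extend the embedded graph to a triangulation $T$. Define a spanning forest $F''$ of $T$ as follows. Hubs are roots, and each attachment is a child of its hub. Every other vertex of $Y'\cap V(\Gamma_0)$ keeps its parent from $F'$, or remains a root. The remaining vertices of $T$ are attached one at a time, without creating new roots. Then $F''$ has $\Oh(m)$ trees. Each of its root paths contains at most one attachment, and its other vertices in $Y'$ lie on one root path of $F$.

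Apply Lemma~\ref{lem:surface} to $T$ and $F''$. For every attachment $x$, add $D_x$ to all bags containing $x$. For a vortex vertex $w$, the attachments $x$ with $w\in D_x$ form a path in $T$, so the bags containing $w$ form a subtree. Restricting the bags to $Y'$ gives a tree decomposition of $\Gamma[Y']$ in which every bag is covered by $\Oh(\sqrt m)$ root paths of $F$.

Assign each vertex of $K\cap Y'$ to a node whose bag contains it. For each component $Q$ of $G-Y$, assign all of $K\cap Q$ to a node whose bag contains the clique $N(Q)\cap Y'$. Choose a node $z$ such that each subtree left by removing $z$ is assigned at most $|K|/2$ vertices. Delete root paths covering the bag of $z$, and let $C$ be a remaining component of $G[V(F)]$.

If $C$ avoids $Y'$, then it lies in one component of $G-Y$ and we are done. Otherwise $C\cap Y'$ is connected in $\Gamma[Y']$, so all bags meeting it belong to one of the subtrees left by removing $z$. Every component of $G-Y$ that meets $C$ has a neighbor in $C\cap Y'$. Hence all of $K\cap C$ is assigned to that subtree.
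\end{proof}

\subparagraph*{Splits.} A \emph{split} of an instance $I=(G,c,\sigma,\bar\sigma)$ consists of an arc set $B$, a set $R$ of links for $\sigma$ in $G$, a set $\bar R$ of links for $\bar\sigma$ in the reversal of $G$, and a partition $\Pp$ of $V(G)$. Its \emph{price} is $c(B)$ plus the costs of all its links. For $C\in\Pp$, the \emph{piece} $I_C$ is the instance $(G,c_B,\sigma^R,\bar\sigma^{\bar R})$ with all deadlines outside $C$ changed to $\infty$. Thus each piece keeps the whole digraph, and only the terminals are divided. Splitting does not increase the rank.

\begin{lemma}\label{lem:combine}
From solutions $E_C$ of the pieces of a split, one can compute in polynomial time a solution of $I$ whose cost is at most the price plus $\sum_{C\in\Pp}c_B(E_C)$.
\end{lemma}
\begin{proof}
Take the union of $B$, all sets $E_C$, and a cheapest path under $c_B$ for each link. This set meets $\sigma^R$, and its reversal meets $\bar\sigma^{\bar R}$. Apply Lemma~\ref{lem:sound} in both directions.
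\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm:split}
There is a constant $\gamma$ for which the following holds. Let $I$ be an instance on a $\Delta$-tame digraph, with $k$ terminals and rank at most $a$, where $a\geq1$. Let $M\geq1$ and $t\geq3$ be integers, and put $p=\gamma t\sqrt{M\log n}$. In time $n^{\Oh(pa)}$ one can compute a list of splits of $I$ such that, for every $\Delta$-shallow solution $E$ with $c(E)\leq M\Delta$, some listed split has the following properties:
\begin{enumerate}[label=(\roman*),nosep]
\item its price is at most $\gamma p\Delta$;
\item every piece has at most $k/2+\gamma pa$ terminals;
\item $\sum_{C\in\Pp}\opt(I_C)\leq(1+3/t)\,c(E)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first construct the split from $E$, and explain at the end how to list it. Write $E=H\cup\bar H$ as in the definition of shallowness. Let $A$ be given by Lemma~\ref{lem:sep} for the underlying graph and the set of terminals, and put $G^*=G-A$. Clusters always mean clusters of $G$, weighted by $E$.

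\emph{Slabs.} Call two vertices of $G^*$ \emph{near} if $G^*$ has a path of cost at most $\Delta$ from one of them to the other. The endpoints of every arc are near. The \emph{base} of a component of $G^*$ is its first vertex in the input order. The \emph{layer} of a vertex is its distance from the base in the undirected graph of the relation ``near''. All vertices of a path of cost at most $\Delta$ in $G^*$ are pairwise near, so they lie in two consecutive layers. It also follows that, within a component, the vertices of layers $0,\ldots,i$ induce a connected underlying graph.

Fix an offset modulo $t$. For each component and each integer $b$ congruent to the offset, the layers $b,\ldots,b+t-1$ form a \emph{slab}, and the layers $b-1,\ldots,b+t$ form its \emph{extension}. An arc of $G$ has endpoints in at most two extensions, and it has endpoints in two for at most three of the offsets. We may therefore choose the offset so that
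\begin{equation}\label{eq:slabs}
\sum_{\text{slabs }S}c\bigl(\{e\in E\colon e\text{ has an endpoint in the extension of }S\}\bigr)\leq(1+3/t)\,c(E).
\end{equation}

\emph{Hitting the heavy paths.} Call a canonical path of $G^*$ \emph{heavy} if the clusters that it meets and that are disjoint from $A$ have total weight greater than $\Delta$. We claim that there is a family $\Zz$ of at most $\lceil4M\ln n\rceil$ clusters, all disjoint from $A$, such that every heavy path meets one of them. Suppose that heavy paths exist, and sample that many clusters disjoint from $A$, independently and with probability proportional to weight. The total weight is at most $2M\Delta$. So a fixed heavy path is missed with probability less than $(1-\frac1{2M})^{4M\ln n}\leq n^{-2}$, and the union bound proves the claim.

Two kinds of canonical paths of $G^*$ are now $\kappa$-light for $E$. The first are paths of cost at most $\Delta$ that avoid $\bigcup\Zz$, for which we exempt the clusters meeting $A$. The second are paths contained in one cluster, which we exempt. One-vertex paths of $G$ are light for the same reason.

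\emph{The separator.} Start with the family $\Ss$ of one-vertex paths on the vertices of $A$. At most one slab has more than $k/2$ terminals. If there is none, then $\Ss$ is complete. Otherwise, let this slab $S$ consist of the layers $b,\ldots,b+t-1$ of a component with base $v_0$. Let $W$ consist of the layers $0,\ldots,\max(0,b-2)$ of that component. No vertex of $W$ other than $v_0$ lies in the extension of $S$.

We build a rooted forest $F$ in the underlying graph of $G^*$, beginning on the set $U_0=W\cup\bigcup\Zz$. In each cluster of $\Zz$, choose a root and take the tree of canonical paths from it to the other vertices of the cluster. If $v_0$ is not yet covered, make it a root. As $W$ is connected, its remaining vertices can be attached without new roots.

For $i=1,\ldots,2t+4$, let $U_i$ consist of the vertices of $G^*$ at distance at most $\Delta$ \emph{from} $U_{i-1}$ if $i$ is odd, and at distance at most $\Delta$ \emph{to} $U_{i-1}$ if $i$ is even. Extend $F$ to $U_i$ by the best paths from, or to, $U_{i-1}$. Every two steps cover at least one further layer, so the final forest covers the extension of $S$. It has $m\leq|\Zz|+1=\Oh(M\log n)$ trees.

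A root path of $F$ meets each set $U_i\setminus U_{i-1}$, if at all, in a canonical path that costs at most $\Delta$ and avoids $\bigcup\Zz$. Its remaining vertices lie in $W$ or on one canonical path inside a cluster of $\Zz$. Take the at most $\kappa\sqrt m$ root paths given by Lemma~\ref{lem:sep}, and for each add these at most $2t+5$ light paths to $\Ss$. Also add the one-vertex path $v_0$. For large enough $\gamma$ we have $|\Ss|\leq p$.

For each slab, delete $V(\Ss)$ from the subgraph induced by its extension, and call the resulting components the \emph{regions} of the slab. Every region contains at most $k/2$ terminals of its slab. For $S$ this follows from Lemma~\ref{lem:sep}, since $V(\Ss)$ contains every vertex of the chosen root paths that lies in the extension of $S$. For the other slabs it is trivial.

\emph{The split.} Let $B$ be the arc set of $\Ss$. Let $\Pp$ consist of the singletons of $V(\Ss)$ and the nonempty intersections of regions with their own slabs. Let $R$ and $\bar R$ be given by Theorem~\ref{thm:patterns}, applied to $H$ and, after reversing all arcs, to $\bar H$. The price is at most $p\Delta+2(2\kappa+1)p\Delta$. A part contains at most $\max(1,k/2)$ old terminals, and the links create at most $2p(a+\kappa)$ new ones. This proves (i) and (ii) for large enough $\gamma$.

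For (iii), we construct a solution $E_C$ of each piece. If $C$ is a singleton of $V(\Ss)$, let $E_C=B$. If $C$ comes from a region $Q$, let $E_C$ consist of $B$ and the arcs of $E$ with an endpoint in $Q$. No arc joins two regions of the same slab, so~\eqref{eq:slabs} gives $\sum_Cc_B(E_C)\leq(1+3/t)\,c(E)$. We check that $E_C$ meets the first schedule of $I_C$. The second is symmetric.

Let $v\in C$ have a finite deadline $\tau=d^R(v)$. We have $\tm_{H\cup B}(v)\leq\tau$, with times taken with respect to $\sigma$, because $H$ meets $\sigma$ and by Theorem~\ref{thm:patterns}(b). Choose a path $P$ in $H\cup B$ that leads to $v$ from a vertex $u$ with $r(u)\leq\tau$.

If $P$ meets $V(\Ss)$, let $w$ be its last vertex in $V(\Ss)$. By Theorem~\ref{thm:patterns}(a) we have $\gen_R(w)\leq\tau$, so $w$ is reached in $B$ from a vertex $x$ with $r^R(x)\leq\tau$. If $P$ avoids $V(\Ss)$, the same conclusion holds with $w=x=u$.

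It remains to see that the part $P'$ of $P$ from $w$ to $v$ lies in $E_C$. This is trivial if $v\in V(\Ss)$, as then $w=v$. Otherwise, no arc of $P'$ has its head in $V(\Ss)$. Thus $P'$ is a path of $H$ and costs at most $\Delta$. Its vertices after $w$ form a path in $G^*-V(\Ss)$ and are within one layer of $v$. They therefore lie in the region $Q$, and all arcs of $P'$ belong to $E_C$.

\emph{The list.} The split is determined by $A$, the offset, the endpoints of the at most $p$ paths of $\Ss$, and at most $2p(a+\kappa)$ links. There are $n^{\Oh(pa)}$ choices of these data, and we list all that define a split.
\end{proof}

\section{Reduction to tame digraphs}\label{sec:tame}

We now remove the assumptions of tameness and shallowness. The first two lemmas give a directed low-diameter decomposition. They use the region growing of Seymour~\cite{Seymour} and a standard multiplicative-weights argument; compare~\cite{BNW,BFHL}. We include the proofs because we need a deterministic version in which distances are measured after the deletion.

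\begin{lemma}\label{lem:grow}
There is an integer $\lambda=\Oh(\log^2n)$ such that, given $G$, $c$, $\Delta$ and positive arc capacities $\mu$, one can find in polynomial time an arc set $X$ for which $G-X$ is $\Delta$-tame and $\mu(X)\leq\frac\lambda\Delta\sum_e\mu(e)c(e)$.
\end{lemma}
\begin{proof}
Put $\Phi=\sum_e\mu(e)c(e)$. If $\Phi=0$, take $X=\emptyset$. Otherwise, first delete all arcs of cost greater than $\Delta$. Their capacity is at most $\Phi/\Delta$. Then repeat the following step as long as some cluster $Z$ of the current digraph has vertices $u,v$ with $\dist(u,v)>\Delta$.

The out-ball around $u$ and the in-ball around $v$, both of radius $\Delta/2$ and taken in $Z$, are disjoint. By symmetry, assume that the first has at most $|Z|/2$ vertices. Let $D_\rho=\{x\in Z\colon\dist(u,x)\leq\rho\}$, and let
\[
f(\rho)=\frac\Phi n+\sum_{e=(x,y),\ x\in D_\rho,\ y\in Z}\mu(e)\cdot\min\{c(e),\,\rho-\dist(u,x)\}.
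\]
This function is continuous and piecewise linear, with values between $\Phi/n$ and $\Phi/n+\Phi$. Its derivative is at least the capacity of the arcs from $D_\rho$ to $Z\setminus D_\rho$. As $\ln f$ grows by at most $\ln(n+1)$, for some $\rho<\Delta/2$ this capacity is at most
\[
\frac{2\ln(n+1)}\Delta\Bigl(\frac\Phi n+\sum_{e\text{ incident with }D_\rho}\mu(e)c(e)\Bigr).
\]
Find such a ball among the at most $n$ candidates, and delete these arcs.

Each step increases the number of clusters, so there are fewer than $n$ steps. A step at least halves the cluster of every vertex of the chosen ball. Hence an arc is incident with a chosen ball at most $2\log n$ times. The bound follows with $\lambda=\lceil1+2\ln(n+1)(1+2\log n)\rceil$.
\end{proof}

\begin{lemma}\label{lem:list}
Given $G$, $c$ and $\Delta$, one can compute in polynomial time a list of arc sets $X$, each with $G-X$ being $\Delta$-tame, such that every arc set $E$ satisfies $|E\cap X|\leq3+3\lambda c(E)/\Delta$ for some listed $X$.
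\end{lemma}
\begin{proof}
Put $\pi(e)=n^{-2}+\lambda c(e)/\Delta$, and start with $\varphi(e)=1$ for every arc. Perform $N=\lceil2n^2\log n\rceil$ rounds. In each round, apply Lemma~\ref{lem:grow} with $\mu=\varphi/\pi$, list the resulting set $X$, and multiply $\varphi(e)$ by $1+1/(n^2\pi(e))$ for each $e\in X$.

A round increases $\sum_e\varphi(e)$ by $\mu(X)/n^2\leq\sum_e\varphi(e)/n^2$. So at the end this sum is at most $n^2\exp(N/n^2)\leq2^{3N/n^2}$. Since $1+x\geq2^x$ on $[0,1]$, an arc $e$ that lies in $j$ listed sets ends with $\varphi(e)\geq2^{j/(n^2\pi(e))}$. Hence $j\leq3N\pi(e)$. The average of $|E\cap X|$ over the list is therefore at most $3\sum_{e\in E}\pi(e)$, which gives the claim.
\end{proof}

The few deleted arcs that a solution uses can be guessed, together with the order in which it reaches them. The order excludes circular dependence, much as orderings of a bag certify acyclicity in the algorithm of~\cite{Bonamy} for general digraphs.

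\begin{theorem}\label{thm:tame}
Let $I$ be an instance with $k$ terminals and rank at most $a$. Let $\Delta>0$, let $M\geq1$ be an integer, and put $q=3+(3\lambda+2)M$. In time $n^{\Oh(q)}$ one can list pairs $(J,I')$, where $J$ is an arc set and $I'$ is an instance on a $\Delta$-tame spanning subdigraph with unchanged costs, such that:
\begin{enumerate}[label=(\roman*),nosep]
\item every $I'$ has at most $k+2q$ terminals and rank at most $a+q$;
\item for every pair and every solution $E'$ of $I'$, the set $E'\cup J$ is a solution of $I$;
\item if $\opt(I)\leq M\Delta$, then for some pair, $I'$ has a $\Delta$-shallow solution of cost $\opt(I)-c(J)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We try every set $X$ from Lemma~\ref{lem:list} and every set $J$ of at most $q$ arcs. The digraph of $I'$ is $G-X$. We describe the new schedule $\sigma'=(r',d')$ that replaces $\sigma$. The other schedule is treated independently and in the same way, with all arcs reversed.

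The new times are pairs, ordered lexicographically. A finite release time $\tau$ becomes $(\tau,0)$, and a finite deadline $\tau$ becomes $(\tau,|J|)$. We then try all ways of giving some arcs of $J$ a \emph{label} $(\tau,j)$, where $\tau$ is a finite release time of $\sigma$ and $1\leq j\leq|J|$. For each arc $(u,v)$ with label $(\tau,j)$, we replace $r'(v)$ by its minimum with $(\tau,j)$, and $d'(u)$ by its minimum with $(\tau,j-1)$. There are $n^{\Oh(q)}$ choices in total, and (i) is immediate.

For (ii), we show by induction on $(\tau,j)$ that $r'(v)=(\tau,j)$ implies $\tm_{E'\cup J}(v)\leq\tau$, where times refer to $\sigma$. If $j=0$, then $r(v)=\tau$. Otherwise some arc $(u,v)\in J$ has label $(\tau,j)$. Then $u$ is reached in $E'$ from a vertex $w$ with $r'(w)\leq(\tau,j-1)$, and the induction hypothesis applies to $w$. Finally, a vertex with old deadline $\tau$ is reached in $E'$ from a vertex $w$ with $r'(w)\leq(\tau,|J|)$, so its time in $E'\cup J$ is at most $\tau$.

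For (iii), write an optimal solution as $E=H\cup\bar H$, where $H$ and $\bar H$ are inclusion-minimal for their respective schedules. Then $H$ is a forest of out-trees: it suffices to keep one search forest, grown from the released vertices in order of release time. As long as $H$ has a path of cost greater than $\Delta$, take such a path whose first arc is as deep as possible, and remove that arc. The subtree detached by the removal has no such path. The chosen paths are therefore arc-disjoint, and at most $M$ arcs are removed. Do the same for the reversal of $\bar H$. Choose a listed $X$ with $|E\cap X|\leq3+3\lambda M$, and let $J$ consist of $E\cap X$ and the removed arcs. Then $|J|\leq q$, and neither $H\setminus J$ nor $\bar H\setminus J$ has a path of cost greater than $\Delta$.

It remains to choose labels so that $H\setminus J$ meets $\sigma'$. For a vertex $v$ with $\tau(v):=\tm_H(v)<\infty$, consider the paths of $H$ that lead to $v$ from vertices released at $\tau(v)$. Let $j(v)$ be the least number of arcs of $J$ on such a path. Give an arc $(u,v)\in H\cap J$ the label $(\tau(v),j(v))$ if $\tau(u)=\tau(v)<\infty$ and $j(u)=j(v)-1$.

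On a path attaining $j(v)$, the function $\tau$ is constant, and every prefix attains the value of $j$ at its last vertex. So the last arc of $J$ on this path, if there is one, has label $(\tau(v),j(v))$. In either case, $v$ is reached in $H\setminus J$ from a vertex $w$ with $r'(w)\leq(\tau(v),j(v))$. Every vertex $v$ with a finite new deadline has $\tau(v)<\infty$ and $d'(v)\geq(\tau(v),j(v))$. Hence $H\setminus J$ meets $\sigma'$. The same argument applies to $\bar H$, so $E\setminus J$ is the required solution.
\end{proof}

\section{The approximation scheme}\label{sec:algo}

We obtain the algorithm by alternating Theorems~\ref{thm:tame} and~\ref{thm:split}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write the input as an instance of rank $1$, which we may assume to be feasible. Set
\begin{align*}
L&=\lceil\log n\rceil, & t&=\lceil8L/\varepsilon\rceil, & M&=\lceil4\gamma^4t^4\log n\rceil,\\
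q&=3+(3\lambda+2)M, & a&=1+Lq, & p&=\gamma t\sqrt{M\log n},
\end{align*}
and $\ell=q+\gamma pa$. A recursive call on an instance $I$ at depth $i$, starting from $i=0$, works as follows.
\begin{enumerate}[nosep]
\item If the arcs of cost $0$ form a solution, return them.
\item If $i=L$, solve $I$ exactly by Theorem~\ref{thm:FR}, provided that it is feasible and has at most $2\ell+1$ terminals. Otherwise report failure.
\item If $i<L$, try every $\Delta=2^jc(e)/M$, where $e$ is an arc of positive cost and $0\leq j\leq2L$. Try every pair $(J,I')$ from Theorem~\ref{thm:tame} and every split of $I'$ from Theorem~\ref{thm:split}. Solve the pieces recursively. If none of them fails, combine their solutions by Lemma~\ref{lem:combine} and add $J$. Return the cheapest set found, or report failure if there is none.
\end{enumerate}
An instance at depth $i$ has rank at most $1+iq$. So every $I'$ has rank at most $a$, and Theorem~\ref{thm:split} applies. By Lemma~\ref{lem:combine} and Theorem~\ref{thm:tame}(ii), every returned set is a solution.

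We claim that a call at depth $i$, on a feasible instance $I$ with at most $n/2^i+2\ell$ terminals, returns a solution of cost at most $\alpha_i\opt(I)$, where $\alpha_i=(1+4/t)^{L-i}$. This is clear if $\opt(I)=0$ or $i=L$, and we proceed by downward induction on $i$.

Taking $e$ to be the most expensive arc of an optimal solution, we see that one of the values of $\Delta$ satisfies $\opt(I)\leq M\Delta\leq2\opt(I)$. For this value, take the pair $(J,I')$ from Theorem~\ref{thm:tame}(iii), and the split that Theorem~\ref{thm:split} gives for the shallow solution of $I'$. The pieces are feasible, and the number of terminals in each is at most
\[
\tfrac12\bigl(n/2^i+2\ell+2q\bigr)+\gamma pa=n/2^{i+1}+2\ell.
\]
By the choice of $M$, the price of the split is at most
\[
\gamma p\Delta\leq2\gamma^2t\sqrt{\frac{\log n}M}\cdot\opt(I)\leq\frac{\opt(I)}t.
\]
By induction, the returned solution costs at most
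\[
c(J)+\frac{\opt(I)}t+\alpha_{i+1}\Bigl(1+\frac3t\Bigr)\bigl(\opt(I)-c(J)\bigr)\leq\alpha_{i+1}\Bigl(1+\frac4t\Bigr)\opt(I).
\]
This proves the claim. The approximation ratio is $\alpha_0\leq\exp(4L/t)\leq\exp(\varepsilon/2)\leq1+\varepsilon$.

For the running time, we have $q=\Oh(t^4\log^3n)$, $a=\Oh(t^4\log^4n)$ and $p=\Oh(t^3\log n)$. Hence $\ell=\Oh(t^7\log^5n)=\Oh(\varepsilon^{-7}\log^{12}n)$. Each call takes time $n^{\Oh(\ell)}$ and makes $n^{\Oh(\ell)}$ recursive calls. The total time is $n^{\Oh(\ell L)}=n^{\Oh(\varepsilon^{-7}\log^{13}n)}$.
\end{proof}

\section{Conclusions}\label{sec:concl}

We have shown that \textsc{DST} and \textsc{SCSS} have quasi-polynomial-time approximation schemes in planar and minor-free digraphs. We made no attempt to optimize the exponent.

The main remaining question is whether polynomial time suffices. To our knowledge this is open even for \textsc{Node-Weighted Steiner Tree} in planar graphs. Our algorithm spends $\Theta(\log n)$ bits on each link, whereas the encoding of Bonamy et al.~\cite{Bonamy} spends $\Oh(1)$ bits per boundary vertex. In the planar case, their bound would give polynomially many states if the interaction across each separator could be confined to $\Oh(\log n)$ vertices fixed in advance.

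It would also be interesting to treat the asymmetric traveling salesman problem in planar digraphs. A tour pays for every traversal of an arc, so the paths that meet a separator cannot share it for free, and Theorem~\ref{thm:patterns} does not apply.

\end{document}
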